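\documentclass[12pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{lemma*}{Lemma}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ind}{ind}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\RG}{\mathrm{R}\Gamma}
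\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hcon}{\mathcal{H}^{\mathrm{con}}}
\newcommand{\Hcoh}{\mathcal{H}^{\mathrm{coh}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\hG}{\hat{G}}
\newcommand{\hB}{\hat{B}}
\newcommand{\hT}{\hat{T}}
\newcommand{\hP}{\hat{P}}

\title{The Derived Depth Zero Category of a Split $p$-Adic Group as Coherent Sheaves, at Every Prime $l\neq p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a split reductive group with connected centre and simply connected derived group. For every prime $l\neq p$, bad primes included, we prove Bezrukavnikov's equivalence between the monodromic affine Hecke category of $G$ and coherent sheaves on the Steinberg stack of the dual group. The equivalence holds with $l$-adic integer or mod $l$ coefficients and is compatible with Frobenius. It follows that the derived category of depth zero representations of $G(F)$, and in particular its unipotent part, embeds fully faithfully into ind-coherent sheaves on the stack of tame Langlands parameters.
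\end{abstract}

\section{Introduction}

Fix a non-archimedean local field $F$ whose residue field has $q$ elements and characteristic $p$, a prime $l\neq p$, and a split reductive group $G$ with dual group $\hG$.

With complex coefficients, the block of $G(F)$ containing the trivial representation is the module category of the Iwahori--Hecke algebra. In characteristic $l$ this breaks down when $l$ is not banal. For $\GL_n$, Vign\'eras \cite{Vig03} identified part of the block with modules over an affine Schur algebra. Berry then recovered the whole derived block from a dg enhancement of that algebra, first for $n=2$ and $l$ odd dividing $q+1$ \cite{Ber24}, and later in general \cite{Ber25}. Those papers leave two problems open: to describe the derived block concretely, and to treat other groups.

A uniform answer is conjectured in \cite{Hel23,BCHN24,Zhu20,FS21}: the derived category of smooth representations should embed into ind-coherent sheaves on the stack of Langlands parameters. In depth zero the stack is
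\[
\Loc=\{(\varphi,\sigma)\in\hG\times\hG : \varphi\sigma\varphi^{-1}=\sigma^q\}/\hG .
\]
Zhu \cite{Zhu25} reduced this case, by taking the categorical trace of Frobenius, to an equivalence between two forms of the affine Hecke category. One form, $\Hcon$, consists of monodromic sheaves on the loop group of $G$. The other, $\Hcoh$, consists of ind-coherent sheaves on the Steinberg stack of $\hG$.

In characteristic zero this equivalence is due to Bezrukavnikov \cite{Bez16} for unipotent monodromy; see \cite{DT25,Zhu25} for general monodromy. Bezrukavnikov and Riche \cite{BR22,BR24} proved it for unipotent monodromy over fields whose characteristic exceeds the Coxeter number, with further exclusions in types $E_7$ and $E_8$. Zhu's modular embedding inherits these restrictions. To our knowledge neither statement was known in general for smaller $l$, or with integral coefficients.

We remove the restrictions on the coefficients. Assume that $G$ has connected centre and simply connected derived group. This covers $\GL_n$, $\mathrm{GSp}_{2n}$, $G_2$, $F_4$ and $E_8$, and every Dynkin type has such a form. Let $\Lambda$ be the ring of integers of a large enough finite extension of $\mathbb{Q}_l$, or its residue field.

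\begin{theorem*}[Theorem \ref{main}]
For every $l\neq p$ there is a $\Lambda$-linear monoidal equivalence $\Hcon\simeq\Hcoh$ carrying Frobenius to the $q$th power map.
\end{theorem*}

Write $\Mod^0(G(F))$ for the category of smooth depth zero representations over $\Lambda$, and $I^+$ for the pro-$p$ radical of an Iwahori subgroup. Zhu's trace theorems now give the following.

\begin{theorem*}[Theorem \ref{embedding}]
For every $l\neq p$ there is a fully faithful functor
\[
D(\Mod^0(G(F)))\hookrightarrow\IndCoh(\Loc)
\]
sending $\ind_{I^+}^{G(F)}\Lambda$ to the coherent Springer sheaf.
\end{theorem*}

The role of the Hecke or Schur algebra is played by the endomorphisms of a coherent complex $\mathcal{P}$ built from Bott--Samelson varieties.

\begin{corollary*}[Corollary \ref{algebra}]
We have $\Ext^i(\mathcal{P},\mathcal{P})=0$ for $i\neq0$, and $\Mod^0(G(F))$ is equivalent to the category of right $\End(\mathcal{P})$-modules.
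\end{corollary*}

The proof does not use central sheaves or the modular representation theory of Lie algebras. We instead list five axioms, prove the following, and check the axioms on each side.

\begin{lemma*}[Theorem \ref{recognition}]
Any two monoidal categories satisfying the axioms of Definition \ref{datum} are equivalent.
\end{lemma*}

The difficult axiom on the coherent side is the orthogonality of standard and costandard objects, for the whole affine Weyl group. We reduce it to a statement about the finite Weyl group twisted by a line bundle $\theta_\lambda$. That statement follows from a count of torus weights, which does not see the characteristic.

\begin{lemma*}[Lemma \ref{weights}]
If $\Xi$ is a Bott--Samelson object for the finite Weyl group, then $\RHom(\one,\theta_\lambda\star\Xi)=0$ unless $\lambda$ is a sum of positive roots.
\end{lemma*}

Several ingredients come from earlier work. Comparing the two sides through Soergel bimodules and the Steinberg section is the strategy of \cite{BR22,BR24}. Our bimodules are a multiplicative form of those of Abe \cite{Abe21}, and related descriptions of the constructible side appear in \cite{BY13,EE24}. The Whittaker object is adapted from \cite{BY13,HNY13}, and the rank one calculation from \cite{BR12}. Bounding the weights of local cohomology along attracting cells is a technique of \cite{Tel00,HL15}.

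Our embedding matches Deligne--Lusztig inductions with their spectral counterparts, but it depends on a choice made in Lemma \ref{frobenius}. We do not compare it with the spectral action of \cite{FS21}. We also do not describe its image by a singular support condition, or treat other isogeny types.

\subsection{Organisation of the Paper}

Section \ref{prelim} fixes notation and defines the two categories. Section \ref{recog} gives the axioms and proves that they determine the category. Sections \ref{con} and \ref{coh} verify them for $\Hcon$ and $\Hcoh$ respectively. Section \ref{padic} takes the trace of Frobenius and draws the consequences for $G(F)$.

\section{Preliminaries}\label{prelim}

Let $G\supset B\supset T$ be split connected reductive over $\bZ$. We assume throughout that the centre of $G$ is a torus and that its derived group is simply connected. The dual group $\hG\supset\hB\supset\hT$ then has the same two properties. Put $\bX=X_*(T)=X^*(\hT)$. Unless we say otherwise, roots are those of $\hG$, and the positive ones are those of $\hB$. Let $Q^+\subset\bX$ be the monoid generated by the positive roots.

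Write $W_f$ for the finite Weyl group and $W=\bX\rtimes W_f$ for the extended affine Weyl group, with translations $t_\lambda$. We take the base alcove to be antidominant with the origin in its closure. Let $S\supset S_f$ be the simple reflections, $|w|$ the length, and $\Omega$ the group of elements of length zero, which is free abelian. Thus $|t_\lambda v|=|t_\lambda|+|v|$ for $\lambda$ dominant and $v\in W_f$. For $s\in S$, let $\alpha_s$ be the positive root whose reflection is the linear part of $s$.

The braid group of $W$ has generators $T_w$ with $T_xT_y=T_{xy}$ whenever lengths add. It contains a copy $\{\theta_\lambda\}$ of $\bX$, with $\theta_\lambda=T_{t_\lambda}$ for $\lambda$ dominant.

\begin{lemma}\label{braids}
\begin{enumerate}
\item The braid group is generated by the $T_s$ for $s\in S_f$ and the $\theta_\lambda$, subject to the finite braid relations, to $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$, and to
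\begin{equation}\label{bernstein}
T_s\theta_\lambda=\theta_\lambda T_s\ \text{ if }\langle\lambda,\alpha_s^\vee\rangle=0,\qquad
\theta_\lambda=T_s\theta_{s\lambda}T_s\ \text{ if }\langle\lambda,\alpha_s^\vee\rangle=1 .
\end{equation}
\item For $s\in S$, the element $T_s$ is conjugate to $T_{s'}$ for some $s'\in S_f$.
\item If $w\notin W_f$, then $T_w=T_u^{-1}\theta_\nu T_{u'}$ with $u,u'\in W_f$ and $\nu$ dominant and nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is the Bernstein presentation; see \cite[Chapter 3]{Mac03} and \cite[Section 1]{BR12}. It passes from the weight lattice to $\bX$, which surjects onto the weight lattice with central kernel.

For the second, the same surjectivity shows that $\Omega$ moves an affine node to a finite node, except in types $G_2$, $F_4$ and $E_8$. In those types the affine node is attached to its neighbour by a simple bond, and the braid relation conjugates one to the other.

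For the third, take a point $y$ of the base alcove very close to the origin, and $u\in W_f$ such that $u(wy-y)$ is dominant. Then $uw=t_\nu u'$, where $\nu=uw(0)$ is dominant and nonzero. Let $\mu$ be very dominant. The segment from $t_\mu uy$ to $t_\mu uwy$ crosses walls only in the direction away from the base alcove. So $|t_\mu uw|=|t_\mu u|+|w|$, which gives $\theta_\mu T_uT_w=\theta_{\mu+\nu}T_{u'}$.
\end{proof}

Fix a positive integer $m$ prime to $pl$. We assume that $\Lambda$ contains $\sqrt q$ and the $pm$th roots of unity, and we shall enlarge it once more in Lemma \ref{frobenius}. Dual groups are taken over $\Lambda$. Put $R=\cO(\hT)$, with basis $e^\lambda$, and $\fc=\Spec R^{W_f}$.

Let $A$ be the completion of $R$ at the $m$-torsion points of the special fibre. It is a finite product of power series rings over $\Lambda$, on which $W$ acts through $W_f$. It has an automorphism $[q]\colon e^\lambda\mapsto e^{q\lambda}$, which multiplies each $1-e^\alpha$ by a unit. Call an $A$-module \emph{small} if it is finite over $\Lambda$. Let $\fT\subset\hT$ be the union of the spectra of the small quotients of $A$.

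Categories are stable $\infty$-categories unless they are called additive, fibre products and sheaf operations are derived, and $\IndCoh$ is the ind-completion of $\Coh$. Set
\[
\cX=\hB/\hB,\qquad \cY=\hG/\hG,\qquad \cZ=\cX\times_{\cY}\cX ,
\]
with quotients taken by conjugation. These are the loop stacks of $\mathrm{pt}/\hB$, $\mathrm{pt}/\hG$ and $\hB\backslash\hG/\hB$. As $\cX$ is smooth, and proper over $\cY$, convolution $\star$ makes $\Coh(\cZ)$ monoidal. Its unit $\one$ is the structure sheaf of the diagonal. The dualising sheaf of $\cX$ is trivial, so the $*$ and $!$ conventions for convolution agree.

\begin{definition}
The \emph{coherent Hecke category} is $\Hcoh=\IndCoh(\cZ\times_{\hT}\fT)$. Equivalently, it is the full subcategory of $\IndCoh(\cZ)$ generated by the coherent complexes supported over a small quotient of $A$.
\end{definition}

The right adjoint $E\mapsto\hat E$ of the inclusion into $\IndCoh(\cZ)$ is monoidal. If $E,E'$ are coherent and $\RHom(E,E')$ is perfect over $R$, then
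\begin{equation}\label{completion}
\RHom(\hat E,\hat E')=A\otimes_R\RHom(E,E').
\end{equation}
The map $g\mapsto g^q$ is an automorphism of the parts of $\cX$ and $\cY$ lying over $\fT$ and its image in $\fc$. Pullback along it is a monoidal autoequivalence $\phi$ of $\Hcoh$.

\begin{theorem}\label{steinberg}
The map $\hG\to\fc$ has a section $\Sigma$ with the following properties.
\begin{enumerate}
\item The natural map $\fc\times_{\cY}\cX\to\hT$ is an isomorphism.
\item The map $\hG\times\fc\to\hG$, $(g,c)\mapsto g\Sigma(c)g^{-1}$, is smooth, and its image is the set of regular elements.
\end{enumerate}
\end{theorem}

\begin{proof}
Steinberg's section \cite{Ste65} is defined over $\bZ$, and both claims may be checked on geometric fibres. There they hold in every characteristic for a group with simply connected derived group and smooth centre; see \cite[Section 2]{BR22}.
\end{proof}

Finally, let $LG$ be the loop group over $\bar{\mathbb{F}}_q$, with loop variable $\varpi$. Let $I$ be the standard Iwahori subgroup and $I^+$ its pro-unipotent radical. We use the \'etale sheaf theory of \cite{Zhu25}. In it, the monodromic sheaves on $T$ with monodromy in $\fT$ form a monoidal category equivalent to $\IndCoh(\fT)$.

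\begin{definition}
The \emph{constructible Hecke category} $\Hcon$ is the convolution category of $\Lambda$-sheaves on $I^+\backslash LG/I^+$ that are $T$-monodromic with monodromy in $\fT$. We write $\phi$ for pushforward along Frobenius.
\end{definition}

\section{Recognising an Affine Hecke Category}\label{recog}

For $a\in\End(\one)$ we write $\one/a$ for the cone of $a$.

\begin{definition}\label{datum}
A \emph{Hecke datum} consists of a presentable $\Lambda$-linear monoidal category $\cH$, an isomorphism $A\cong\REnd(\one)$, invertible objects $\Delta_w$ for $w\in W$, and an object $\cW$ of a right $\cH$-module category. Putting $\nabla_w=(\Delta_{w^{-1}})^{-1}$, we require the following.
\begin{enumerate}
\item[(H1)] $\Delta_x\star\Delta_y\cong\Delta_{xy}$ when lengths add. On $\Delta_w$, the right action of $a\in A$ is the left action of $w(a)$.
\item[(H2)] For $s\in S$ there is a triangle $\Delta_s\to\nabla_s\to\one/(1-e^{\alpha_s})$.
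\item[(H3)] $\RHom(\one,\nabla_w)=0$ for $w\neq1$.
\item[(H4)] $A\to\REnd(\cW)$ is an isomorphism, and $\cW\star\Delta_w\cong\cW$ for all $w$.
\item[(H5)] The objects $M\otimes_A\Delta_w$, for $M$ small, are compact and generate $\cH$.
\end{enumerate}
A \emph{Frobenius} is a $\Lambda$-linear monoidal autoequivalence $\phi$ acting on $A$ by $[q]$, together with a compatible autoequivalence of the module category, such that the isomorphism classes of $\cW$ and of each $\Delta_w$ are preserved.
\end{definition}

Fix a Hecke datum, and let $\cH^\flat$ be the thick subcategory generated by the $\Delta_w$. By (H1) and (H2) it is closed under convolution. Its objects are dualisable, being built from invertible ones.

Given a triangle as in (H2), let $\Xi_s$ be the fibre product of $\nabla_s$ and $\one$ over $\one/(1-e^{\alpha_s})$. There are triangles
\begin{equation}\label{xi}
\one\to\Xi_s\to\nabla_s,\qquad \Delta_s\to\Xi_s\to\one .
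\end{equation}
Let $\cT$ be the additive monoidal subcategory generated by the $\Delta_\omega$ for $\omega\in\Omega$ and by the $\Xi_s$, for all choices of triangle. Its thick closure is $\cH^\flat$, and any Frobenius preserves it.

We compare $\cT$ with a category of bimodules. Put $\delta=\prod_\alpha(1-e^\alpha)$, with the product over all roots.

\begin{definition}
An object of $\mathcal{C}$ is an $A$-bimodule $M$, finite projective as a left module, with a decomposition $M[\delta^{-1}]=\bigoplus_{w\in W}M_w$ such that $xa=w(a)x$ for $x\in M_w$. Morphisms are bimodule maps respecting the decompositions, and the monoidal product is $\otimes_A$. Let $A_w$ be the free rank one object in degree $w$, and put
\[
B_s=\{(a,b)\in A_1\oplus A_s : a\equiv b \bmod (1-e^{\alpha_s})\}.
\]
Let $\mathcal{S}\subset\mathcal{C}$ be the full additive monoidal subcategory generated by the $B_s$ and the $A_\omega$.
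\end{definition}

Twisting by $[q]$ is a monoidal autoequivalence of $\mathcal{S}$. Call an object of $\cH$ \emph{flagged} if it is an iterated extension of objects $\nabla_w$, without shifts.

\begin{lemma}\label{flagged}
If $N$ is flagged and $E\in\cT$, then $N\star E$ and $N\star E^\vee$ are flagged.
\end{lemma}

\begin{proof}
It suffices to take $N=\nabla_w$ and $E=\Xi_s$. If $ws>w$ we use the first triangle of \eqref{xi}. If $ws<w$ we use the second, together with $\nabla_w\star\Delta_s\cong\nabla_{ws}$. Dualising \eqref{xi} gives triangles of the same two shapes for $\Xi_s^\vee$.
\end{proof}

\begin{lemma}\label{soergel functor}
The functor $\bV(N)=\Hom(\cW,\cW\star N)$ takes flagged objects to $\mathcal{C}$, and triangles of flagged objects to short exact sequences. It is monoidal on products of objects of $\cT$ and their duals. Moreover $\bV(\Xi_s)\cong B_s$ and $\bV(\Delta_\omega)\cong A_\omega$.
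\end{lemma}

\begin{proof}
By (H4), if $N$ is flagged then $\cW\star N$ is a finite direct sum of copies of $\cW$. So $\bV(N)$ is free and $\bV$ is exact. For the same reason the map
\[
\bV(N)\otimes_A\bV(N')\to\bV(N\star N'),\qquad f\otimes f'\mapsto(f\star N')\circ f',
\]
is bijective. By (H1), $\bV(\Delta_w)$ and $\bV(\nabla_w)$ are isomorphic to $A_w$ as bimodules.

To get the decomposition, invert $\delta$ on morphisms in $\cH^\flat$. This is the quotient by the thick subcategory generated by the $(\one/\delta)\star\Delta_w$. As $\delta$ is $W$-invariant, that subcategory is a two-sided ideal, so the quotient is monoidal. In the quotient $\Delta_s\cong\nabla_s$, so $w\mapsto\Delta_w$ is multiplicative up to isomorphism. By (H3) there are then no morphisms of any degree between distinct $\Delta_w$, and no $\Delta_w$ has self-extensions. A flagged object therefore splits canonically into isotypic parts indexed by $W$. This decomposes $\bV(N)[\delta^{-1}]$, functorially and compatibly with products.

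Finally, $\bV(\Xi_s)$ is the fibre product of $A$ and $\bV(\nabla_s)$ over $A/(1-e^{\alpha_s})$, and both maps are onto. As $A$ is a finite product of local rings, some generator of $\bV(\nabla_s)$ maps to $1$. Hence $\bV(\Xi_s)\cong B_s$.
\end{proof}

\begin{proposition}\label{soergel}
For $E,E'\in\cT$ the complex $\RHom(E,E')$ lies in degree zero, and $\bV\colon\cT\to\mathcal{S}$ is a monoidal equivalence. It carries any Frobenius to the twist by $[q]$.
\end{proposition}

\begin{proof}
Monoidal functors preserve duals. So by Lemma \ref{flagged} it suffices to treat $\RHom(\one,N)$ for $N$ flagged. We have $\Ext^1(\one,\nabla_w)=0$ for all $w$, including $w=1$. The flag may therefore be reordered to give a triangle $\one^{\oplus k}\to N\to N'$, where $N'$ is flagged by objects $\nabla_w$ with $w\neq1$. By (H3), $\RHom(\one,N)=A^k$.

The module $\bV(N')$ is free and has no component in degree $1\in W$. Hence
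\[
\Hom_{\mathcal{C}}(A,\bV(N))=\bV(N)\cap\bV(N)_1=\bV(\one^{\oplus k})=A^k .
\]
So $\bV$ is fully faithful on $\cT$, and its image is $\mathcal{S}$ by Lemma \ref{soergel functor}. Given a Frobenius, a choice of isomorphism $\phi\cW\cong\cW$ yields $[q]$-semilinear bijections $\bV(E)\to\bV(\phi E)$. They are natural and monoidal, and they respect the decompositions because $\phi\Delta_w\cong\Delta_w$.
\end{proof}

\begin{lemma}\label{envelope}
Let $\cT'$ be a full additive monoidal subcategory of an idempotent complete $\Lambda$-linear monoidal category, and suppose that all $\RHom$ complexes in $\cT'$ lie in degree zero. Then the thick closure of $\cT'$ is the idempotent completion of $K^b(\cT')$. This identification is $\Lambda$-linear, monoidal, and functorial in $\cT'$.
\end{lemma}

\begin{proof}
The mapping spaces of $\cT'$ are discrete, so it is an ordinary $\Lambda$-linear monoidal category. The passage from an additive category to its stable envelope $K^b$ is symmetric monoidal; see \cite[Section 4.8.1]{Lur17}. So the inclusion of $\cT'$ extends canonically to an exact $\Lambda$-linear monoidal functor on $K^b(\cT')$. It is an isomorphism on $\RHom$ between objects of $\cT'$, and hence fully faithful.
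\end{proof}

\begin{theorem}\label{recognition}
Let $\cH$ and $\cH'$ underlie Hecke data. There is a $\Lambda$-linear monoidal equivalence $\cH\simeq\cH'$ that is the identity on $A$ and matches the objects $\Delta_w$ and $\Xi_s$. If both data have a Frobenius, the equivalence can be chosen to intertwine them.
\end{theorem}

\begin{proof}
By Proposition \ref{soergel} and Lemma \ref{envelope}, both $\cH^\flat$ and $\cH'^\flat$ are the idempotent completion of $K^b(\mathcal{S})$, compatibly with Frobenius. The object $\nabla_s$ is the cone of a generator of the free rank one module $\Hom(\one,\Xi_s)$. So the $\Delta_s$ correspond, and hence so do all the $\Delta_w$.

As $A$ is regular, small modules are perfect. By (H5), the compact objects of $\cH$ thus form the thick subcategory of $\cH^\flat$ generated by the $M\otimes_A\Delta_w$, and this is a two-sided ideal. So the equivalence restricts to compact objects, and extends to their ind-completions as a non-unital monoidal equivalence. Such an equivalence is automatically unital \cite[Section 5.4.3]{Lur17}.
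\end{proof}

\section{The Constructible Hecke Category}\label{con}

Let $\Delta_w\in\Hcon$ be the perverse-normalised extension by zero of the universal monodromic local system on $I^+\backslash IwI/I^+$. The $*$-extension is $\nabla_w$.

\begin{proposition}\label{standard}
The $\Delta_w$ are invertible, $\REnd(\one)=A$, and (H1), (H2), (H3) and (H5) hold. The functor $\phi$ acts on $A$ by $[q]$ and preserves the isomorphism class of each $\Delta_w$.
\end{proposition}

\begin{proof}
These are the basic properties of monodromic standard objects, and hold for any $l\neq p$; see \cite[Section 4]{Zhu25}, and also \cite{BY13,Ete24a}. In particular (H3) is adjunction. The triangle in (H2) says that the stalk of $\nabla_s$ along the closed stratum is the cohomology of the monodromy around the coroot $\alpha_s$ of $G$.
\end{proof}

It remains to construct $\cW$. Choose a Chevalley generator $E_a$ for each simple affine root $a$ of $G$, and put $E=\sum_aE_a$. Let $N$ be the subgroup of $G(\bZ[\varpi^{\pm1}])$ generated by $N_G(T)(\bZ)$ and the $\varpi^\lambda$.

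\begin{lemma}\label{lifts}
There is a homomorphism $\Omega\to N$, $\omega\mapsto n_\omega$, such that each $n_\omega$ lifts $\omega$ and permutes the $E_a$.
\end{lemma}

\begin{proof}
Any lift of $\omega$ permutes the $E_a$ up to sign. As the centre of $G$ is a torus, $T(\bZ)$ can change the signs at the finite nodes arbitrarily. So some lift fixes $E$, except possibly for the sign at the affine node of each simple factor.

By \cite{Kos59}, $E$ is regular semisimple over $\mathbb{Q}(\varpi)$, and the basic invariant of top degree of a simple factor is a nonzero linear function of the coefficient at the affine node. So the lift fixes $E$. The stabiliser of $E$ in $N$ lies in a torus over $\mathbb{Q}(\varpi)$, and hence is abelian. As $\Omega$ is free abelian, the lifts can be chosen to form a homomorphism.
\end{proof}

Let $U^-\subset G[\varpi^{-1}]$ be the unipotent ind-group opposite to $I^+$. Let $\psi\colon U^-\to\mathbb{G}_a$ be the homomorphism given by the sum of the coordinates along the generators $E_{-a}$ opposite to the $E_a$. The $n_\omega$ normalise $I^+$, $T$ and $U^-$, and they preserve $\psi$.

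Acting on the left through the $n_\omega$, the group $\Omega$ permutes the components of $LG/I^+$ simply transitively. The monodromic sheaves on $\Omega\backslash LG/I^+$ form a right $\Hcon$-module. Let $j\colon U^-\times T\to\Omega\backslash LG/I^+$ be the open cell and $\mathcal{L}$ a nontrivial Artin--Schreier sheaf. Put
\[
\cW=j_*(\psi^!\mathcal{L}\boxtimes\one).
\]

\begin{proposition}\label{whittaker}
The object $\cW$ satisfies (H4). Thus $\Hcon$ is a Hecke datum, and $\phi$ is a Frobenius.
\end{proposition}

\begin{proof}
A cocharacter of the product of $T$ and the loop rotation torus contracts $U^-$ to a point. So $U^-$ is a union of acyclic varieties, and $\psi^!\mathcal{L}\boxtimes-$ is fully faithful. So is $j_*$, and hence $\REnd(\cW)=\REnd(\one)=A$.

Convolution with $\Delta_\omega$ is right translation by $n_\omega$. On the quotient by $\Omega$ this is conjugation by $n_\omega$, which preserves $\cW$.

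Let $s\in S$ have simple affine root $a$. Let $P$ be the corresponding minimal parahoric, $L$ its reductive quotient, and $U_L$ the image of $I^+$ in $L$. Write $U^-=U'\rtimes U_{-a}$. The open subset $U^-P/I^+$ is isomorphic to $U'\times L/U_L$. The sheaf $\cW$ is the $*$-extension from this subset of $(\psi|_{U'})^!\mathcal{L}\boxtimes\cW_L$, where $\cW_L$ is the analogue of $\cW$ for $L$. Convolution with $\Delta_s$ commutes with this extension and acts on the second factor. It therefore suffices to show that $\cW_L\star\Delta_s\cong\cW_L$.

Both sides are $(U_{-a},\psi^*\mathcal{L})$-equivariant. Such sheaves vanish off the open cell $U_{-a}T$, because there $U_{-a}$ acts trivially, and so are determined by their restriction to $T$. The usual $\mathrm{SL}_2$ calculation shows that the restriction of $\cW_L\star\Delta_s$ is the universal local system tensored with a Gauss sum
\[
\RG_c(\mathbb{G}_m,\mathcal{L}\otimes\mathcal{K})[1],
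\]
where $\mathcal{K}$ is the universal Kummer sheaf along the coroot $\alpha_s$. For a Kummer sheaf of rank one over a field, trivial or not, this complex is one-dimensional and in degree zero. So the Gauss sum is free of rank one over $A$, as required.

These elements generate $W$, which proves (H4). All the data are defined over $\mathbb{F}_q$, so $\phi\cW\cong\cW$.
\end{proof}

\section{The Structure of the Coherent Hecke Category}\label{coh}

We begin in $\Coh(\cZ)$, before completing. Let $\theta_\lambda$ be the line bundle on the diagonal attached to the character $\lambda$ of $\hB$, so that $\theta_\lambda\star\theta_\mu\cong\theta_{\lambda+\mu}$. For $s\in S_f$ with minimal parabolic $\hP$, put
\[
\cZ_s=\cX\times_{\hP/\hP}\cX,\qquad \Xi_s=\cO_{\cZ_s}.
\]

\begin{lemma}\label{rank one}
There are mutually inverse objects $\Delta_s,\nabla_s\in\Coh(\cZ)$ with the following properties.
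\begin{enumerate}
\item They form a triangle as in (H2), and the associated fibre product is $\Xi_s$.
\item $\Delta_s$ and the $\theta_\lambda$ satisfy \eqref{bernstein}. On $\Delta_s$, the right action of $a\in R$ is the left action of $s(a)$.
\item $\cO_{\cX}\star\nabla_s\cong\cO_{\cX}$, and $\Xi_s$ is self-dual.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\eta\in\bX$ with $\langle\eta,\alpha_s^\vee\rangle=1$, and let $V$ be the rank two representation of $\hP$ with weights $\eta$ and $s\eta$. On $\hP/\hP$ it gives a vector bundle with an automorphism $g$, and $\cX$ classifies the $g$-stable lines $L\subset V$. The eigenvalues on $L$ and $V/L$ are $a=e^\eta$ and $b=e^{s\eta}$, and $a-b$ is a unit multiple of $1-e^{\alpha_s}$.

In the $\mathbb{P}^1$-bundle over $\cX$ classifying a second line $L'$, the stack $\cZ_s$ is cut out by
\[
v\mapsto v\wedge gv=v\wedge(g-b)v .
\]
Since $g-b$ maps $V$ into $L$, this equation is the product of the maps $L'\to V/L$ and $g-b\colon L'\to L$. So $\cZ_s$ is the sum of two divisors of degree one on the fibres: the diagonal $D$, and a divisor $C$ meeting $D$ in the locus $a=b$. Put $\nabla_s=\cO_C$ and $\Delta_s=\cO_C(-D)$. The first claim is then clear. Both objects are invariant under exchanging the factors of $\cZ_s$, since the ideal of $C$ in $\cZ_s$ is the annihilator of that of $D$.

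As $C$ has degree one, $\cO_C$ pushes forward to $\cO_{\cX}$ along the first projection, and by symmetry along the second. This gives $\cO_{\cX}\star\nabla_s\cong\cO_{\cX}$. It also identifies the map $\Xi_s\star\nabla_s\to\one\star\nabla_s$ with the restriction $\cO_{\cZ_s}\to\cO_C$, whose kernel is $\one$. Hence $\Delta_s\star\nabla_s\cong\one$, and by symmetry $\nabla_s\star\Delta_s\cong\one$.

From $\cO(-D)=L'\otimes(V/L)^{-1}$ we get $\Delta_s\cong\theta_{-s\eta}\star\nabla_s\star\theta_\eta$, which is the second relation of \eqref{bernstein}. The first holds because, when $\langle\lambda,\alpha_s^\vee\rangle=0$, the line bundle $\theta_\lambda$ comes from $\hP/\hP$. On $C$ the eigenvalue of $g$ on $L'$ is $b$, which gives the claim about $R$.

Finally, $\pi\colon\cX\to\hP/\hP$ is the zero locus of a vertical vector field on a $\mathbb{P}^1$-bundle. Its relative dualising sheaf is therefore trivial, and the kernel $\Xi_s$ of $\pi^*\pi_*$ is self-dual.
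\end{proof}

For a word $\mathbf{s}=(s_1,\dots,s_r)$ put $\Xi_{\mathbf{s}}=\Xi_{s_1}\star\dots\star\Xi_{s_r}$. The next lemma is the main calculation of the paper.

\begin{lemma}\label{weights}
Let $\mathbf{s}$ be a word of length $r$ in $S_f$, and let $k$ be the number of its subexpressions with product $1$.
\begin{enumerate}
\item $\RHom(\one,\theta_\lambda\star\Xi_{\mathbf{s}})=0$ unless $\lambda\in Q^+$.
\item $\RG(\cZ,\Xi_{\mathbf{s}})$ is a free $R$-module of rank $2^r$ in degree zero. The natural map identifies $\RHom(\one,\Xi_{\mathbf{s}})$ with a free direct summand of rank $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a complex $N$ of $\hT$-modules \emph{negative} if the weights of its cohomology lie in $-Q^+$, and write $N_0$ for its weight zero part. Under conjugation $\cO(\hB)$ is negative, with weight zero part $R$. Functions on the unipotent radical of $\hB$ are negative too, with weight zero part $\Lambda$. The Hochschild complex thus shows that, for a bounded below negative complex $N$ of $\hB$-modules,
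\begin{equation}\label{hochschild}
\RG(\hB,N)=N_0,\qquad \RG(\hB,\lambda\otimes N)=0\ \text{ for }\lambda\notin Q^+ .
\end{equation}

For a $\hB$-variety $Y$, let $Y^{\mathrm{fix}}\subset\hB\times Y$ be the derived scheme of pairs $(b,y)$ with $by=y$. Then $\cZ=(\hG/\hB)^{\mathrm{fix}}/\hB$. Now let $Y\to\hG/\hB$ be the Bott--Samelson variety of $\mathbf{s}$. Taking loop stacks commutes with fibre products, so $\Xi_{\mathbf{s}}$ is the pushforward of the structure sheaf of $Y^{\mathrm{fix}}$.

The $\hT$-fixed points of $Y$ are the subexpressions $x=(x_1,\dots,x_r)$, with $x_i\in\{1,s_i\}$. Let $Y_x$ be the set of $[g_1,\dots,g_r]\in Y$ with $g_1\cdots g_i\in\hB x_1\cdots x_i\hB$ for all $i$. These cells are $\hB$-stable. They can be ordered so that initial unions are closed, and so that the $k$ cells lying over the base point of $\hG/\hB$ come first.

The standard chart $\mathbb{A}^r$ at $x$ has coordinates $z_i$ of weights $-\beta_i$, where $\beta_i=-x_1\cdots x_i(\alpha_{s_i})$ is a root. Put $J=\{i:\beta_i<0\}$. The cell $Y_x$ is the subspace of the chart on which $z_i=0$ for $i\in J$.

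We compute the local cohomology $N(x)$ of $\cO_{Y^{\mathrm{fix}}}$ along $\hB\times Y_x$. Consider the open set of $(b,z)\in\hB\times\mathbb{A}^r$ with $bz\in\mathbb{A}^r$, which contains $\hB\times Y_x$. On it, $\cO_{Y^{\mathrm{fix}}}$ is the Koszul complex of the functions $f_i=z_i(bz)-z_i$. Its generators $\epsilon_i$ have degree $-1$ and weight $-\beta_i$. By excision, $N(x)$ has a finite $\hT$-equivariant filtration with associated graded
\[
\cO(\hB)\otimes\bigotimes_{i\notin J}\Lambda[z_i]\otimes\bigotimes_{i\in J}z_i^{-1}\Lambda[z_i^{-1}]\otimes\bigwedge(\epsilon_1,\dots,\epsilon_r)\,[-\#J].
\]
For $i\notin J$, both $z_i$ and $\epsilon_i$ have a negative root as weight. For $i\in J$, the element $z_i^{-1}$ has weight $\beta_i<0$ and occurs at least once, while $\epsilon_i$ has weight $-\beta_i$ and occurs at most once. So $N(x)$ is negative. Its weight zero part is $R\cdot\prod_{i\in J}\epsilon_iz_i^{-1}$, which lies in degree zero.

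By \eqref{hochschild}, $\RG(\cZ,\Xi_{\mathbf{s}})$ is therefore an iterated extension of $2^r$ copies of $R$. Let $N$ be the local cohomology of $\Xi_{\mathbf{s}}$ along the fibre $\hB$ of $(\hG/\hB)^{\mathrm{fix}}$ over the base point. It is an iterated extension of the first $k$ complexes $N(x)$. So $N$ is negative, and $N_0$ is a free direct summand of $\RG(\cZ,\Xi_{\mathbf{s}})$ of rank $k$.

It remains to compare $N$ with $N'=\RHom(\cO_{\hB},\Xi_{\mathbf{s}})$, computed on $(\hG/\hB)^{\mathrm{fix}}$ without equivariance. The coordinates $z_i$ on the big cell of $\hG/\hB$ have the positive roots as weights. The open set of $(b,z)$ with $z$ and $bz$ in the big cell is affine. On it, $(\hG/\hB)^{\mathrm{fix}}$ is the complete intersection $f_i=z_i(bz)-z_i=0$, and $\hB$ is given by $z_i=0$. Write $f_i=\sum_ja_{ij}z_j$ with homogeneous $a_{ij}$.

Tate's construction \cite{Tat57} now gives a free resolution of $\cO_{\hB}$, by adjoining an exterior variable for each $z_i$ and a divided power variable for each $f_i$. All these variables have positive roots as weights. So the free generators of the resolution have weights in $Q^+$, and only the generator $1$ has weight zero. As $N'=\RHom(\cO_{\hB},N)$, we conclude that $N'$ is negative and that $N'_0\to N_0$ is an isomorphism. Since
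\[
\RHom(\one,\theta_\lambda\star\Xi_{\mathbf{s}})=\RG(\hB,\lambda\otimes N'),
\]
both claims follow from \eqref{hochschild}.
\end{proof}

The empty word gives $\REnd(\one)=R$. By Theorem \ref{steinberg}, the category $\IndCoh(\fc\times_{\cY}\cX)=\IndCoh(\hT)$ is a right module for convolution. Let $\cW=\cO_{\hT}$, which is the pullback of $\cO_{\cX}$. Lemma \ref{rank one} and the vanishing of the Picard group of $\hT$ give
\begin{equation}\label{W}
\cW\star\Delta_s\cong\cW\cong\cW\star\theta_\lambda .
\end{equation}
The functor $\bV(E)=\RHom(\cW,\cW\star E)$ is pullback along $\Sigma$ to $\hT\times_{\fc}\hT$, and it is monoidal.

From now on we also regard all these objects as objects of $\Hcoh$ and of its module $\IndCoh(\fT)$, by completion. By \eqref{completion}, we have $\REnd(\one)=\REnd(\cW)=A$ there.

\begin{proposition}\label{finite}
In $\Hcoh$, the $\Delta_s$ for $s\in S_f$ satisfy the braid relations. The resulting objects $\Delta_v$ for $v\in W_f$ satisfy $\RHom(\Delta_v,\one)=0$ whenever $v\neq1$.
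\end{proposition}

\begin{proof}
We first work over $R$. By Lemma \ref{rank one}, $\bV(\Xi_s)$ is the module of pairs in $R\oplus R_s$ that agree modulo $1-e^{\alpha_s}$. It is generated as a bimodule by the function $1$, because $e^\eta-e^{s\eta}$ is a unit multiple of $1-e^{\alpha_s}$.

So for $\mathbf{s}$ as in Lemma \ref{weights}, the module $M=\bV(\Xi_{\mathbf{s}})$ is free of rank $2^r$, and is spanned by tensors $a_0\otimes\dots\otimes a_r$ with $a_i\in R$. Each such tensor is the restriction of a function on $\cZ_{s_1}\times_{\cX}\dots\times_{\cX}\cZ_{s_r}$. Thus $\Gamma(\cZ,\Xi_{\mathbf{s}})\to M$ is a surjection of free modules of equal rank, and hence bijective.

By Lemma \ref{weights}, $\bV$ therefore identifies $\Hom(\one,\Xi_{\mathbf{s}})$ with a direct summand of $M$ of rank $k$. This summand lies in the submodule on which the two actions of $R$ agree. That submodule is $M\cap M_1$, and it also has rank $k$. So the two coincide. By the self-duality of $\Xi_s$, the functor $\bV$ is fully faithful on the $\Xi_{\mathbf{s}}$, and they have no other extensions.

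By \eqref{completion} and the flatness of $A$ over $R$, the same holds in $\Hcoh$. So the additive monoidal subcategory generated by the $\Xi_s$ for $s\in S_f$ is equivalent to the subcategory of $\mathcal{S}$ generated by the corresponding $B_s$. By Propositions \ref{soergel} and \ref{whittaker}, it is equivalent to the analogous subcategory of $\Hcon$. By Lemma \ref{envelope} the two thick closures are monoidally equivalent. The equivalence matches the $\nabla_s$, these being the cones of generators of $\Hom(\one,\Xi_s)$. Both claims hold in $\Hcon$, and so they hold in $\Hcoh$.
\end{proof}

By Lemmas \ref{braids}(1) and \ref{rank one} and Proposition \ref{finite}, we obtain a homomorphism from the braid group of $W$ to the isomorphism classes of invertible objects of $\Hcoh$. Let $\Delta_w$ be the image of $T_w$.

\begin{proposition}\label{axioms}
The objects $\Delta_w$ and $\cW$ satisfy (H1)--(H4).
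\end{proposition}

\begin{proof}
Axioms (H1) and (H4) need only be checked on generators, where they follow from Lemma \ref{rank one} and \eqref{W}. Axiom (H2) holds for $s\in S_f$. For general $s$ we conjugate the triangle using Lemma \ref{braids}(2).

Axiom (H3) says that $\RHom(\Delta_w,\one)=0$ for $w\neq1$. For $w\in W_f$ this is Proposition \ref{finite}. Otherwise, Lemma \ref{braids}(3) gives $\Delta_w\cong\Delta_u^{-1}\star\theta_\nu\star\Delta_{u'}$ with $u,u'\in W_f$ and $\nu$ dominant and nonzero. Then
\[
\RHom(\Delta_w,\one)\cong\RHom(\one,\theta_{-\nu}\star\Delta_u\star\Delta_{u'}^{-1}).
\]
The object $\Delta_u\star\Delta_{u'}^{-1}$ lies in the thick subcategory generated by the $\Xi_{\mathbf{s}}$ for words $\mathbf{s}$ in $S_f$. As $-\nu\notin Q^+$, the right side vanishes by Lemma \ref{weights}(1).
\end{proof}

\begin{lemma}\label{generation}
The objects $\theta_\lambda\star\Xi_{\mathbf{s}}$, for words $\mathbf{s}$ in $S_f$, classically generate $\Coh(\cZ)$. Consequently $\Hcoh$ satisfies (H5).
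\end{lemma}

\begin{proof}
The Bruhat decomposition stratifies $\cZ$ by the smooth stacks $H/H$, where $H=\hB\cap v\hB v^{-1}$ and $v\in W_f$. If $\mathbf{s}$ is a reduced word for $v$, then $\theta_\lambda\star\Xi_{\mathbf{s}}$ is supported on the strata indexed by $v'\le v$. Away from the strata with $v'<v$, it is the line bundle on $H/H$ attached to $\lambda$. By d\'evissage it suffices to show that these line bundles generate $\Coh(H/H)$.

Grade by the height of $\hT$-weights. Then $\cO(H)$ is a polynomial ring over $R$ on generators of negative height. For $E\in\Coh(H/H)$, the restriction of $E$ to $\hT$ is perfect and has finitely many weights. Let $h$ be the largest height occurring in $E$. The part $E_h$ of height $h$ is perfect on $\hT/\hT$, so it is generated by characters, and there is an equivariant map $\cO(H)\otimes_RE_h\to E$. On restriction to $\hT$, the cone of this map vanishes in height $h$ and agrees with $E$ in all other heights. After finitely many such steps the restriction is zero, and then so is the complex, by the graded Nakayama lemma.

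A compact object $E$ of $\Hcoh$ is a direct summand of $K\otimes_RE$ for some Koszul complex $K$ with small cohomology. The completions of the $\theta_\lambda\star\Xi_{\mathbf{s}}$ lie in the thick subcategory generated by the $\Delta_w$. This gives (H5).
\end{proof}

\begin{lemma}\label{frobenius}
After a finite unramified extension of $\Lambda$, the functor $\phi$ is a Frobenius on the Hecke datum $\Hcoh$.
\end{lemma}

\begin{proof}
The $q$th power map acts on $A$ by $[q]$, and it commutes with the maps from $\cX$ to $\mathrm{pt}/\hT$ and to $\hP/\hP$. So $\phi$ preserves the classes of the $\theta_\lambda$ and the $\Xi_s$ for $s\in S_f$. It therefore preserves those of the $\nabla_s$, and of all the $\Delta_w$.

To extend $\phi$ to the module, we need $\gamma\in\hG(A^{W_f})$ with
\[
\gamma\,\Sigma([q]c)\,\gamma^{-1}=\Sigma(c)^q ,
\]
where $c$ is the tautological point of $\fc(A^{W_f})$. At each closed point, $\Sigma(c)$ has finite order prime to $p$, so $\Sigma(c)^q$ generates the same cyclic group and is regular. By Theorem \ref{steinberg}(2), the scheme of solutions $\gamma$ is smooth over $A^{W_f}$ and has nonempty closed fibres. As $A^{W_f}$ is a finite product of complete local rings, there is a solution once the residue field has been enlarged.

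Such a $\gamma$ makes $\Sigma$ commute with the $q$th power maps. It thus gives a compatible automorphism of the part $\fT$ of $\fc\times_{\cY}\cX$, and pullback along it preserves $\cW$.
\end{proof}

\begin{theorem}\label{main}
For every $l\neq p$ there is a $\Lambda$-linear monoidal equivalence $\Hcon\simeq\Hcoh$. It is the identity on $A$, matches the objects $\Delta_w$ and $\Xi_s$, and intertwines the two functors $\phi$.
\end{theorem}

\begin{proof}
By Propositions \ref{whittaker} and \ref{axioms} and Lemmas \ref{generation} and \ref{frobenius}, both categories are Hecke data with a Frobenius. Apply Theorem \ref{recognition}.
\end{proof}

\section{Passing to the $p$-adic Group}\label{padic}

Take $m$ divisible by the prime-to-$l$ part of $q^{\#W_f}-1$. Then every fixed point of $[q]$ on $\fc$ lies in the image of $\fT$.

The stack $\Loc$ is the fixed point stack of $g\mapsto g^q$ on $\cY$. There is a correspondence
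\[
\cZ\longleftarrow\Loc\times_{\cY}\cX\longrightarrow\Loc ,
\]
whose first map records a $\sigma$-stable flag and its translate by $\varphi$. Write $\ch$ for pullback followed by pushforward. The first map has finite Tor-dimension and the second is proper, so $\ch$ preserves coherence. It is unchanged by completion. The \emph{coherent Springer sheaf} $\ch(\one)$ is the pushforward of the structure sheaf of the derived stack of $\hB$-valued parameters.

For a standard parahoric $P\subset G(F)$, write $P^+$ for its pro-$p$ radical. The category $\Mod^0(G(F))$ is a direct factor of the category of smooth representations, with progenerator $\bigoplus_P\ind_{P^+}^{G(F)}\Lambda$; see \cite{Dat09}. Let $\mathbf{W}$ be the finite set of reduced words in the Weyl groups of the standard parahorics.

We need the following facts about the categorical trace $\Tr(\cH,\phi)$, which receives a functor $E\mapsto[E]$ from $\cH$. They do not depend on any equivalence between the two Hecke categories, and they hold for every $l\neq p$. We normalise the shift so that $[\one]$ lies in degree zero.

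\begin{theorem}\label{traces}
Let $F=\mathbb{F}_q((\varpi))$.
\begin{enumerate}
\item $\Tr(\Hcon,\phi)$ is equivalent to the category $\mathrm{Shv}^{\mathrm{tame}}(\mathrm{Isoc}_G)$ of tame $\Lambda$-sheaves on the stack of $G$-isocrystals. The sheaves supported at the trivial isocrystal form a full subcategory equivalent to $D(\Mod^0(G(F)))$.
\item If $E$ is supported on a standard parahoric, then $[E]$ is the parahoric induction of the Deligne--Lusztig complex of $E$. In particular $[\one]=\ind_{I^+}^{G(F)}\Lambda$. The $[\Xi_{\mathbf{s}}]$ for $\mathbf{s}\in\mathbf{W}$ are finitely generated projective, and their sum is a progenerator of $\Mod^0(G(F))$.
\item There is a fully faithful continuous functor $\Tr(\Hcoh,\phi)\to\IndCoh(\Loc)$ sending $[E]$ to $\ch(E)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first two claims are in \cite[Section 4]{Zhu25}. For the projectivity and generation statements over the finite reductive quotients, see also \cite{Ete24b}. The third claim is in \cite[Section 2]{Zhu25}, and extends a theorem of \cite{BNP17} in characteristic zero. Zhu allows all tame monodromies. Those outside $\fT$ form a direct factor lying over a part of $\fc$ without $[q]$-fixed points, and so they contribute nothing to the trace.
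\end{proof}

\begin{corollary}\label{isoc}
For $F=\mathbb{F}_q((\varpi))$ and every $l\neq p$, there is a fully faithful continuous functor
\[
\mathrm{Shv}^{\mathrm{tame}}(\mathrm{Isoc}_G)\hookrightarrow\IndCoh(\Loc)
\]
sending $[\Delta_w]$ to $\ch(\Delta_w)$ and $[\Xi_{\mathbf{s}}]$ to $\ch(\Xi_{\mathbf{s}})$.
\end{corollary}

\begin{proof}
Theorem \ref{main} induces an equivalence of traces. Compose it with the functors of Theorem \ref{traces}.
\end{proof}

\begin{theorem}\label{embedding}
Let $F$ be any non-archimedean local field of residue cardinality $q$, and let $l\neq p$. There is a fully faithful continuous $\Lambda$-linear functor
\[
\mathbb{L}\colon D(\Mod^0(G(F)))\hookrightarrow\IndCoh(\Loc).
\]
It sends finitely generated projective representations to coherent complexes, and $\ind_{I^+}^{G(F)}\Lambda$ to the coherent Springer sheaf. It sends the unipotent part to the part of $\Loc$ on which $\sigma$ is unipotent modulo $l$.
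\end{theorem}

\begin{proof}
Suppose first that $F$ has characteristic $p$, and restrict the functor of Corollary \ref{isoc}. Each $\Xi_{\mathbf{s}}\in\Hcoh$ is the completion of a coherent complex, since an affine $\Xi_s$ is conjugate to a finite one by a word in the $\theta_\lambda$ and the finite $\Delta_{s'}$. So the progenerator of Theorem \ref{traces}(2) is sent to a coherent complex. The unipotent part is generated by the summands of the $[\Xi_{\mathbf{s}}]$ cut out by the local factor of $A$ at $1\in\hT$. Theorem \ref{main} is the identity on $A$, which gives the last claim.

For general $F$, let $I_1$ be the first congruence subgroup of the Iwahori group scheme. It is a pro-$p$ group contained in every $P^+$. As $F$ and $\mathbb{F}_q((\varpi))$ have the same residue field, their Hecke algebras of level $I_1$ are isomorphic by \cite[Section 3]{Gan15}. The isomorphism matches double cosets, so it is defined over $\Lambda$, and it matches the subalgebras $\Lambda[P/P^+]$. It therefore identifies the endomorphism algebras of the two progenerators $\bigoplus_P\ind_{P^+}^{G(F)}\Lambda$. So the two depth zero categories are equivalent, compatibly with parahoric induction. The stack $\Loc$ depends only on $q$, and the theorem follows.
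\end{proof}

\begin{corollary}\label{algebra}
Put $\mathcal{P}=\bigoplus_{\mathbf{s}\in\mathbf{W}}\ch(\Xi_{\mathbf{s}})\in\Coh(\Loc)$. Then $\Ext^i(\mathcal{P},\mathcal{P})=0$ for $i\neq0$, and $\Mod^0(G(F))$ is equivalent to the category of right $\End(\mathcal{P})$-modules. Moreover the derived endomorphism algebra of the coherent Springer sheaf is the pro-$p$ Iwahori--Hecke algebra over $\Lambda$, placed in degree zero.
\end{corollary}

\begin{proof}
The complex $\mathcal{P}$ is the image under $\mathbb{L}$ of a progenerator, and the coherent Springer sheaf is the image of the projective representation $\ind_{I^+}^{G(F)}\Lambda$. As $\mathbb{L}$ is fully faithful, both claims follow.
\end{proof}

The corollary is preserved by extension of scalars to $\bar{\mathbb{F}}_l$. In particular, the bounded derived category of finitely generated unipotent $\bar{\mathbb{F}}_l$-representations of $G(F)$ is that of finitely generated modules over the endomorphism algebra of the unipotent part of $\mathcal{P}$. For $G=\GL_n$, this is the category studied in \cite{Ber24,Ber25}.

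\end{document}
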